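# Optimal and higher-order homological stability for surface diffeomorphism groups made discrete

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the optimal linear stability ranges, over $\mathbb Z$ and over $\mathbb Q$, for the discrete diffeomorphism groups of surfaces with one boundary component. We prove secondary stability with integer coefficients, and with slope $4/5$ rationally. Modulo any prime we obtain higher-order stability with slopes tending to $1$. We also show that for every compact manifold $W$, the cohomology of $B\mathrm{Diff}(W)$ with finite coefficients injects into that of the discrete group in all degrees.

## 1. Results

For a compact manifold $W$, let $\mathrm{Diff}_\partial(W)$ be the topological group of $C^\infty$ diffeomorphisms that are the identity near $\partial W$. A superscript $\delta$ denotes the discrete topology. Put
$$G_g=\mathrm{Diff}_\partial(\Sigma_{g,1})^\delta,\qquad \mathrm{Mod}_g=\pi_0\mathrm{Diff}_\partial(\Sigma_{g,1}).$$
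Boundary connected sum with $\Sigma_{1,1}$ gives the stabilization map $s\colon G_g\to G_{g+1}$. Coefficients are integral unless specified. The group $H_d(G_g,G_{g-1})$ means $H_d(G_0)$ for $g=0$ and $0$ for $g<0$, and likewise for $\mathrm{Mod}$.

### The best previous results

* Nariman [N1, Theorems 0.1, 1.14] proved that $s_*\colon H_d(G_g)\to H_d(G_{g+1})$ is an isomorphism for $3d\le 2g-2$ and onto for $3d\le 2g$.
* Miller, Patzt and Petersen [MPP, Theorem 1.5] proved secondary stability after inverting $10$. There is a map
$$H_{d-2}(G_{g-3},G_{g-4};\mathbb Z[\tfrac1{10}])\to H_d(G_g,G_{g-1};\mathbb Z[\tfrac1{10}])$$
that is onto for $4d\le 3g-1$ and an isomorphism for $4d\le 3g-5$.
* Nariman [N1, Corollary 0.7] proved that $H^d(B\mathrm{Diff}_\partial(\Sigma);\mathbb F_p)\to H^d(B\mathrm{Diff}_\partial(\Sigma)^\delta;\mathbb F_p)$ is injective for orientation-preserving diffeomorphisms of a genus $g$ surface when $3d\le 2g-2$. For general manifolds he obtained a rational surjectivity result on $H_3$ [N3].

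### New results

**Theorem A (optimal stability).**

1. The map $H_d(G_g,G_{g-1})\to H_d(\mathrm{Mod}_g,\mathrm{Mod}_{g-1})$ is an isomorphism for $3d\le 2g+5$ and onto for $3d\le 2g+8$.
2. The map $s_*\colon H_d(G_g)\to H_d(G_{g+1})$ is onto for $3d\le 2g+1$. It is an isomorphism over $\mathbb Z[\frac1{10}]$ for $3d\le 2g-1$, and over $\mathbb Q$ for $3d\le 2g$.
3. For every $k\ge1$ we have $H_{2k}(G_{3k},G_{3k-1})\cong\mathbb Z$, and the cokernel of $H_{2k}(G_{3k-1})\to H_{2k}(G_{3k})$ is infinite cyclic.

By (3), surjectivity fails whenever $3d=2g+2$, even rationally. So the slope $2/3$ and the surjectivity bound are optimal. Moreover $H_1(G_g)=H_1(\mathrm{Mod}_g)$ is $\mathbb Z,\ \mathbb Z/10,\ 0$ for $g=1,2,3$. Hence the constant cannot be raised in our rational isomorphism bound, nor in Nariman's integral one. The next two theorems go beyond this slope.

**Theorem B (secondary stability).** There are maps
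$$\tilde\varphi_*\colon H_{d-2}(G_{g-3},G_{g-4};\mathbb Z)\to H_d(G_g,G_{g-1};\mathbb Z)$$
covering the secondary stabilization maps of [GKRW] for mapping class groups. They are onto for $4d\le 3g-1$ and isomorphisms for $4d\le 3g-5$. Rationally they are onto for $5d\le 4g-1$ and isomorphisms for $5d\le 4g-6$.

This removes the inversion of $10$ from [MPP] and raises the rational slope from $3/4$ to $4/5$.

Let $R=\bigoplus_g C_*(B\mathrm{Mod}_g)$, a differential graded algebra under boundary connected sum. Let $\sigma$ be a point of $B\mathrm{Mod}_1$, and put $R_p=R\otimes\mathbb F_p$. We use normalized chains. Differential graded modules are also graded by genus and are bounded below in both gradings. We write $H_{g,d}$ for homology in genus $g$ and degree $d$. Tensor products over differential graded algebras are derived.

**Theorem C (stability of all orders).** For each prime $p$ there is a right $R_p$-module $L_p$ with $H_{g,d}(L_p)=H_d(G_g;\mathbb F_p)$, on which $\sigma$ acts by $s_*$. It splits as
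$$L_p\simeq R_p\oplus I_p,\qquad H_{g,d}(I_p\otimes_{R_p}\mathbb F_p)=0\quad\text{for } d<g+2,$$
and the projection to $R_p$ induces the map given by $G_g\to\mathrm{Mod}_g$.

For every $\mu<1$, the higher stabilization maps $\alpha_1,\dots,\alpha_r$ of Randal-Williams, recalled in (Q4), induce non-nilpotent self-maps of the successive cones $L_p/(\alpha_1,\dots,\alpha_{i-1})$. For some constant $c$,
$$H_{g,d}\big(L_p/(\alpha_1,\dots,\alpha_r)\big)=0\quad\text{for } d<\mu g+c.$$

The splitting comes from a construction that works for all manifolds. It removes both the stable range and the restriction to surfaces from Nariman's injectivity theorem.

**Theorem D.** Let $W$ be a compact smooth manifold, let $D\subset\mathrm{Diff}_\partial(W)$ be a subgroup that is a union of path components, and let $\iota\colon BD^\delta\to BD$ be the natural map. The following hold in all degrees.

1. With coefficients in any local system of finite abelian groups on $BD$, the map $\iota^*$ is split injective and $\iota_*$ is split surjective.
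2. Every torsion class of $H_d(BD;\mathbb Z)$ lies in the image of $\iota_*$. If $H^d(BD;\mathbb Z)$ is finitely generated, then $\iota^*$ is injective on it.
3. If $W$ is closed, every smooth $W$-bundle over a closed manifold is bordant, as a bundle and in the unoriented sense, to a flat bundle.

This is the analogue for diffeomorphism groups of Milnor's injectivity theorem for Lie groups [Mil].

Theorems A–C rest on a transfer principle (Theorem 4.1), which carries vanishing lines from mapping class groups to the groups $G_g$. Its proof develops the use of polynomial coefficients in [CM] and [MPP]. Theorems C and D also use a $p$-adic section of $B\Gamma_n\to BGL_n(\mathbb R)$. For $n=2$ in the oriented case, the idea of obtaining such a section from $SO(2)^\delta$ is in [N1].

## 2. Quoted results

The components of $\mathrm{Diff}_\partial(\Sigma_{g,1})$ are contractible [Sm, Gr]. The groups $\mathrm{Mod}_g$ form a braided monoidal groupoid, and the homomorphisms $\mathrm{Mod}_g\times\mathrm{Mod}_h\to\mathrm{Mod}_{g+h}$ are injective [GKRW, §3]. Let $R/\sigma$ be the cone of right multiplication by $\sigma$, so that $H_{g,d}(R/\sigma)=H_d(\mathrm{Mod}_g,\mathrm{Mod}_{g-1})$. Write $[a,b]$ for the shift by genus $a$ and degree $b$.

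**(Q1)** [GKRW, Theorem 3.4]. The splitting complex is $(g-3)$-connected. Its set of $i$-simplices is
$$\coprod_{g_0+\dots+g_{i+1}=g,\ g_j>0}\mathrm{Mod}_g/(\mathrm{Mod}_{g_0}\times\dots\times\mathrm{Mod}_{g_{i+1}}).$$

**(Q2)** [GKRW, Theorem B]. We have $H_{g,d}(R/\sigma)=0$ for $3d<2g$. For $k\ge1$, we have $H_{3k,2k}(R/\sigma)\cong\mathbb Z$ and $H_{3k+1,2k+1}(R/\sigma)\otimes\mathbb Q=0$.

**(Q3)** [GKRW, Theorem A and §5]. There is a map of left $R$-modules $\varphi\colon (R/\sigma)[3,2]\to R/\sigma$ whose cone has no homology for $4d<3g$, and no rational homology for $5d<4g$. After inverting $10$ one may take $\varphi_*$ to be multiplication by $\lambda/10$, for a class $\lambda\in H_2(\mathrm{Mod}_3)$.

**(Q4)** [RW, Theorem A], applied to mapping class groups. For every prime $p$ and $\mu<1$ there are left $R_p$-modules $Q_0=R_p,Q_1,\dots,Q_r$ and non-nilpotent module maps $\alpha_i\colon Q_{i-1}[n_i,d_i]\to Q_{i-1}$, with cone $Q_i$ and $d_i/n_i<\mu$, such that $H_{g,d}(Q_r)=0$ for $d<\mu g+c$, for some $c$. We use this only for the last part of Theorem C.

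**Structures.** Let $X$ be a space with an action of $GL_n=GL_n(\mathbb R)$. An *$X$-structure* on an $n$-manifold $W$ is a section of $\mathrm{Fr}(W)\times_{GL_n}X\to W$. Fix a section over $\partial W$, let $F_X(W)$ be the space of its extensions, and form the Borel construction
$$\mathcal M_X(W)=F_X(W)/\!\!/\mathrm{Diff}_\partial(W).$$

Suppose $X$ is $(n+1)$-connected. By obstruction theory, $F_X(W)$ and the space of boundary conditions are simply connected. Restriction to the boundary is a $\mathrm{Diff}_\partial(W)$-invariant fibration. Hence $\mathcal M_X(W)$ is independent of the boundary condition, up to equivalence over $B\mathrm{Diff}_\partial(W)$.

Let $B\Gamma_n$ be Haefliger's classifying space, and let $X_n$ be the frame bundle of its universal normal bundle. Thus $X_n$ is the homotopy fibre of $B\Gamma_n\to BGL_n$.

**(Q5)** (Mather–Thurston [T, Mat]; for this form see [N1, §1.2] and [N2, §5.1].) The space $X_n$ is $(n+1)$-connected. Classifying the Haefliger structure of the universal flat bundle gives a map
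$$B\mathrm{Diff}_\partial(W)^\delta\to\mathcal M_{X_n}(W)$$
over $B\mathrm{Diff}_\partial(W)$, which is a homology isomorphism on homotopy fibres. Extending diffeomorphisms by the identity corresponds to gluing on a fixed structure.

**(Q6)** [JMO, §1, Theorem 1.4]. Let $H$ be a compact connected Lie group. A closed subgroup $P$ is *$p$-stubborn* if its identity component is a torus, $\pi_0P$ is a $p$-group, and $N_H(P)/P$ is finite with no nontrivial normal $p$-subgroup. The category $\mathcal O$ of orbits $H/P$ with $P$ $p$-stubborn has finite morphism sets, and
$$\operatorname{hocolim}_{H/P\in\mathcal O}\ (H/P)/\!\!/H\longrightarrow BH$$
is an $\mathbb F_p$-homology isomorphism.

**(Q7)** [Mil, Lemma 3]. If $P$ is a Lie group with solvable identity component, then $BP^\delta\to BP$ is an $\mathbb F_p$-homology isomorphism.

## 3. Polynomial modules

The estimate in this section is a special case of the derived representation stability proved in [MPP]. We give a short proof of the precise form we need.

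Consider sequences $V=(V(g))_{g\ge0}$, where $V(g)$ is a $\mathbb Z\mathrm{Mod}_g$-module, with tensor product
$$(V\otimes V')(g)=\bigoplus_{a+b=g}\mathrm{Ind}_{\mathrm{Mod}_a\times\mathrm{Mod}_b}^{\mathrm{Mod}_g}V(a)\otimes V'(b).$$
The unit is $\mathbb Z$ in genus $0$. The sequence $U$ with $U(g)=\mathbb Z$ for all $g$ is an augmented algebra, and tensoring with $U$ is exact.

A right $U$-module is a sequence $V$ with unital, associative maps $\rho_j\colon V(m)\to V(m+j)$. These are $\mathrm{Mod}_m\times\mathrm{Mod}_j$-equivariant, where $\mathrm{Mod}_j$ acts trivially on the source. Using the braiding $\beta_{m,j}\colon m\oplus j\to j\oplus m$, define
$$\ell_j=\beta_{m,j}\,\rho_j\colon V(m)\to V(j+m).$$
The hexagon identities give $\ell_j\rho_k=\rho_k\ell_j$ and $\ell_i\ell_j=\ell_{i+j}$. So every right $U$-module is naturally a bimodule.

Let $\Delta_jV(m)$ be the cokernel of $\ell_j\colon V(m)\to V(j+m)$. Then $\Delta_jV$ is a right $U$-module with a commuting action of $\mathrm{Mod}_j$. Say that $V$ has *degree* $\le-1$ if $V=0$. For $r\ge0$, say that $V$ has degree $\le r$ if, for all $j\ge1$, the map $\ell_j$ is injective and $\Delta_jV$ has degree $\le r-1$.

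Write $\mathrm{Bar}$ for the normalized bar complex, and put $K=\mathrm{Bar}(\mathbb Z,U,\mathbb Z)$. For $g\ge1$, the complex $K(g)$ is the augmented chain complex of the splitting complex, shifted up by two. By (Q1), $K(g)$ is a complex of free abelian groups with no homology below degree $g$.

**Lemma 3.1.** If $V$ has degree $\le r$, then $\mathrm{Bar}(V,U,\mathbb Z)(g)$ has no homology below degree $g-r$.

*Proof.* We induct on $r$, the case $r=-1$ being trivial. Let
$$C'=\mathrm{Bar}\big(\mathbb Z,U,\mathrm{Bar}(V,U,\mathbb Z)\big).$$

Choose a free right resolution $P\to V$. By naturality of $\ell$, it is a resolution of bimodules. Hence $\mathrm{Bar}(V,U,\mathbb Z)$ is quasi-isomorphic to $\bar P=P\otimes_U\mathbb Z$ as a complex of left $U$-modules. The maps $\ell_j$ with $j>0$ vanish on $\bar P$, so $C'\simeq K\otimes\bar P$. This has $\bar P$ as a summand. It therefore suffices to prove the vanishing for $C'(g)$.

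In bidegree $(a,b)$, the double complex $C'(g)$ is the sum of the modules $\mathrm{Ind}_\Lambda^{\mathrm{Mod}_g}V(m)$ over the decompositions
$$g=i_1+\dots+i_a+m+k_1+\dots+k_b,\qquad i_\bullet,k_\bullet>0,\quad m\ge0.$$
Here $\Lambda$ is the corresponding product of mapping class groups. Put $j=i_1+\dots+i_a$.

Define a second double complex $C$ by replacing $V(m)$ with $V(j+m)$. The first $a+1$ factors of $\Lambda$ act on $V(j+m)$ through $\mathrm{Mod}_{j+m}$. The face that merges $i_a$ with $m$ now uses the identity of $V(j+m)$ in place of $\ell_{i_a}$. The maps $\ell_j$ define an injective chain map $C'(g)\to C$.

Fix $h=j+m$ and $k_1,\dots,k_b$. By the projection formula, the corresponding part of $C$, with its differential in the $a$-direction, is induced from $\mathrm{Bar}(\mathbb Z,U,U)(h)\otimes V(h)$. This is acyclic for $h>0$. The terms with $h>0$ thus form an acyclic subcomplex of $C$, with quotient $V(0)\otimes K(g)$. So $C$ has no homology below degree $g$.

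Now filter $C/C'(g)$ by $j$, which no face increases. The layer $j=0$ vanishes. For $j\ge1$ the layer is induced from the complex of $\mathrm{Mod}_j\times\mathrm{Mod}_{g-j}$-modules
$$K(j)\otimes\mathrm{Bar}(\Delta_jV,U,\mathbb Z)(g-j).$$
By induction, it has no homology below degree $j+(g-j)-(r-1)=g-r+1$. The long exact sequence shows that $C'(g)$ has no homology below degree $g-r$. ∎

A right $U$-module $V$ gives a right $R$-module $R_V=\bigoplus_gC_*(B\mathrm{Mod}_g;V(g))$.

**Corollary 3.2.** Let $V$ have degree $\le r$ and let $\mu\le1$. Let $Q$ be a left $R$-module with $H_{g,d}(Q)=0$ for $d<\mu g+c$. Then $H_{g,d}(R_V\otimes_RQ)=0$ for $d<\mu g+c-r$.

*Proof.* Apply the Eilenberg–Zilber theorem and Shapiro's lemma to each term of the bar complex. This identifies $(R_V\otimes_R\mathbb Z)(g)$ with the chains of $\mathrm{Mod}_g$ with coefficients in $\mathrm{Bar}(V,U,\mathbb Z)(g)$. By Lemma 3.1, it has no homology below degree $g-r$.

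Filter $Q$ by its submodules of genus $\ge h$. In genus $g$ this gives a finite filtration of $R_V\otimes_RQ$, with layers
$$(R_V\otimes_R\mathbb Z)(g-h)\otimes^{\mathbb L}_{\mathbb Z}Q(h),\qquad h\le g.$$
Such a layer has no homology below degree $(g-h-r)+(\mu h+c)$, which is at least $\mu g+c-r$. ∎

## 4. The transfer principle

Fix a $3$-connected $GL_2$-space $X$ and a point $x_0\in X$.

Let $S_1$ be a unit square with a handle attached in its interior. Let $S_g$ consist of $g$ copies of $S_1$ placed side by side, and let $S_g^+$ be $S_g$ with one plain square added on the left. Thus $S_g^+$ is a model of $\Sigma_{g,1}$ for all $g\ge0$.

Put $D_g=\mathrm{Diff}_\partial(S_g)$ for $g\ge1$, and $D_0=1$. The maps $D_g\to\mathrm{Diff}_\partial(S_g^+)\to\mathrm{Mod}_g$ are weak equivalences. We may therefore take $R$ to be the chains on the topological monoid $\mathcal R=\coprod_gBD_g$.

Call a structure *standard* at a point of the planar part if it equals $x_0$ in the coordinate frame. Define:

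* $F(g)$, the structures on $S_g$ that are standard on the boundary, with $F(0)$ a point;
* $F^+(g)$, the structures on $S_g^+$ that are standard on the boundary;
* $F'(g)$, the structures on $S_g^+$ that are standard on the top, right and bottom sides.

Let $\mathcal M(g)$, $\mathcal L(g)$ and $\mathcal L'(g)$ be their respective Borel constructions by $D_g$, formed with the product-preserving bar construction. Concatenation makes $\mathcal M=\coprod_g\mathcal M(g)$ a topological monoid. We get maps of right $\mathcal M$-spaces
$$\mathcal M\to\mathcal L\to\mathcal L'\to\mathcal R.$$
The first map extends a structure by the standard one, and is an equivalence in each genus $g\ge1$.

Put $A=C_*(\mathcal M)$ and $L=C_*(\mathcal L)$. Let $I$ be the homotopy fibre of the map of right $A$-modules $L\to R$.

**Theorem 4.1.** Let $\mu\le1$, and let $N$ be a left $A$-module with $H_{g,d}(R\otimes_AN)=0$ for $d<\mu g+c$. Then $H_{g,d}(I\otimes_AN)=0$ for $d<\mu g+c+2$. Hence
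$$H_{g,d}(L\otimes_AN)\to H_{g,d}(R\otimes_AN)$$
is an isomorphism for $d<\mu g+c+2$ and onto for $d<\mu g+c+3$.

*Proof.* **Step 1: filtering $L$ by $R$-modules.** Let $E\to B$ be a map of graded right $\mathcal M$-spaces, and let $\pi$ be an abelian group. The mapping path space is again a right $\mathcal M$-space, so we may assume the map is a fibration.

Dress's double complex for the Serre spectral sequence [Dr] has, in bidegree $(u,v)$, one copy of $\pi$ for each map $\Delta^u\times\Delta^v\to E$ that covers a map $\Delta^u\to B$. Simplices $\Delta^u\to\mathcal M$ act pointwise on these maps. After normalizing in the $u$-direction, the shuffle product makes the total complex an $A$-module. The inclusion of the row $v=0$, which is $C_*(E;\pi)$, is a quasi-isomorphism of modules.

The good truncations $\tau_{\ge q}$ in the $v$-direction are submodules concentrated in total degrees $\ge q$. The layer $\tau_{\ge q}/\tau_{\ge q+1}$ is equivalent to $C_*(B;\mathcal H_q)[0,q]$, where $\mathcal H_q$ is the local system $H_q(\text{fibre};\pi)$.

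Apply this first to $\mathcal L\to\mathcal L'$. Restriction to the left side is a $D_g$-invariant fibration $F'(g)\to\Omega X$ with fibre $F^+(g)$. So $\mathcal L$ is equivalent to the pullback of the path fibration along an $\mathcal M$-invariant map $\mathcal L'\to\Omega X$. Since $\Omega X$ is simply connected, the local systems are constant, compatibly with the action. The layers are therefore
$$C_*(\mathcal L';H_b(\Omega^2X))[0,b].$$

Next apply it to $\mathcal L'\to\mathcal R$ with each of these coefficient groups. Set
$$V_{a,b}(g)=H_a\big(F'(g);H_b(\Omega^2X)\big).$$
Gluing on a point of $F(j)$ defines $\rho_j\colon V_{a,b}(g)\to V_{a,b}(g+j)$. As $F(j)$ is connected, this map does not depend on the point. So $V_{a,b}$ is a right $U$-module, and $A$ acts on the resulting layers through $R$. These layers are the modules
$$R_{V_{a,b}}[0,a+b].$$

The projection to the layer $(a,b)=(0,0)$ is the map $L\to R$. Hence $I$ is built from the remaining layers.

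**Step 2: $V_{a,b}$ has degree $\le\lfloor a/3\rfloor$.** Write $V=V_{a,b}$ and $\pi=H_b(\Omega^2X)$. Let $J$ be the bottom side of $S_g^+$. The inclusion of $F'(g)$ into the space of structures that are standard on $J$ is a $D_g$-equivariant weak equivalence.

Choose a framing of $S_1$ that is the coordinate framing on its left, bottom and right sides. Concatenation gives a framing of $S_g^+$, which identifies these structures with maps $(S_g^+,J)\to(X,x_0)$. The group $\Pi_g=\pi_1(S_g^+/J)$ is the free product of $g$ copies of $\Pi_1$, which is free of rank two. Thus
$$F'(g)\simeq\mathrm{Map}_*(B\Pi_g,X)\simeq Y^g,\qquad Y=(\Omega X)^2,$$
and $Y$ is $2$-connected. The map $\rho_j$ is induced by inserting base points in the last $j$ coordinates. Equivalently, it is induced by the projection $\Pi_g*\Pi_j\to\Pi_g$.

An element $f\in D_g$ acts by $w\mapsto\gamma_f\cdot(w\circ f^{-1})$, where $\gamma_f\colon(S_g^+,J)\to(GL_2,1)$ records the change of framing. On a factor $\Omega X$, pointwise multiplication by a loop $\gamma$ is homotopic, by reparametrization, to concatenation with the loop $\gamma x_0$. That loop is null-homotopic, so multiplication by $\gamma_f$ is homotopic to the identity. Hence $\mathrm{Mod}_g$ acts on $V(g)$ through its action on $\Pi_g$.

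The braiding $\Pi_m*\Pi_j\to\Pi_j*\Pi_m$ exchanges the factors and conjugates one of them by a boundary word of the other. It therefore commutes with the projections to $\Pi_m$. It follows that
$$(1_k\oplus\beta_{m,j})\,\rho_j\colon V(k+m)\to V(k+j+m)$$
is induced by the base point inclusion $Y^k\times Y^m\to Y^k\times Y^j\times Y^m$.

These inclusions have compatible retractions. Induction on $t$ gives
$$\Delta_{j_t}\cdots\Delta_{j_1}V(m)\cong\tilde H_a\big(Y^{j_1}\wedge\dots\wedge Y^{j_t}\wedge(Y^m)_+;\pi\big),$$
and shows that every $\ell_j$ on these modules is injective. The right side vanishes when $3t>a$, which proves the claim.

**Step 3: the estimate.** The space $Y$ is $2$-connected and $\Omega^2X$ is simply connected. So a nonzero layer of $I$ has $a\ge3$ or $b\ge2$. In either case $a+b-\lfloor a/3\rfloor\ge2$. By Corollary 3.2,
$$R_{V_{a,b}}[0,a+b]\otimes_AN\simeq\big(R_{V_{a,b}}\otimes_R(R\otimes_AN)\big)[0,a+b]$$
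has no homology for $d<\mu g+c+2$.

Since $N$ is bounded below, the connectivity of the filtration stages still tends to infinity after tensoring with $N$. Only finitely many layers matter in each degree, and the theorem follows. ∎

## 5. Proofs of Theorems A and B

Take $X=X_2$. The union of the boundaries of all the $S_g^+$ is a graph, on which the structure classifying the foliation by points is homotopic to the standard one. So (Q5) gives homology isomorphisms $BG_g\to\mathcal L(g)$ over $B\mathrm{Mod}_g$. They carry $s$ to right multiplication by a point of the connected space $\mathcal M(1)$, which we also call $\sigma$.

Let $N=A/\sigma$ be the cone of right multiplication by $\sigma$. It is a left $A$-module, and
$$H_{g,d}(L\otimes_AN)=H_d(G_g,G_{g-1}),\qquad R\otimes_AN=R/\sigma.$$
The map $N\to L\otimes_AN$ is an equivalence in each genus $g\ge2$.

**Proof of Theorem A.** By (Q2), Theorem 4.1 applies to $N$ with $\mu=2/3$ and $c=0$. This gives (1). Combining (1) with (Q2), we obtain
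$$H_d(G_g,G_{g-1})=0\quad\text{for }3d<2g,$$
and, for $k\ge1$,
$$H_{2k}(G_{3k},G_{3k-1})\cong\mathbb Z,\qquad H_{2k+1}(G_{3k+1},G_{3k};\mathbb Q)=0.\tag{5.1}$$
Thus $s_*\colon H_d(G_g)\to H_d(G_{g+1})$ is onto for $3d\le2g+1$ and injective for $3d\le2g-2$.

By (Q3), $\varphi_*$ is onto in bidegree $(3i,2i)$ for all $i\ge1$. So $\lambda^k$ generates $H_{3k,2k}(R/\sigma)[\frac1{10}]$. As $F(3)$ is simply connected, $\lambda$ lifts to $\tilde\lambda\in H_2(\mathcal M(3))$. The class $\tilde\lambda^k\in H_{2k}(\mathcal M(3k))\cong H_{2k}(G_{3k})$ then shows that
$$H_{2k}(G_{3k})\to H_{2k}(G_{3k},G_{3k-1})\cong\mathbb Z$$
is onto after inverting $10$.

The image of this map is the cokernel of $s_*$ in degree $2k$, which proves (3). Its cokernel is the kernel of $s_*$ on $H_{2k-1}(G_{3k-1})$, which therefore vanishes after inverting $10$. This settles the case $3d=2g-1$ of (2).

In the remaining case $3d=2g$ we have $(g,d)=(3k,2k)$. Rational injectivity follows from (5.1) for $k\ge1$ and is trivial for $k=0$. ∎

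**Proof of Theorem B.** We first lift $\varphi$ to a map of $A$-modules. The cofibre sequence $A[4,2]\to A[3,2]\to N[3,2]$ gives an exact sequence
$$H_{3,3}(N)\to H_{4,3}(N)\to\mathrm{Hom}_A(N[3,2],N)\to H_{3,2}(N)\to H_{4,2}(N),$$
where $\mathrm{Hom}$ is taken in the derived category. The functor $R\otimes_A-$ maps it to the analogous sequence for $R/\sigma$.

The four outer maps are isomorphisms by Theorem A(1), since these bidegrees satisfy $g\ge2$ and $3d\le2g+5$. By the five lemma, $\varphi$ has a unique lift $\tilde\varphi\colon N[3,2]\to N$. Let $\tilde\varphi_*$ be the map on homology induced by $L\otimes_A\tilde\varphi$. It covers $\varphi_*$.

Let $C$ be the cone of $\tilde\varphi$, so that $R\otimes_AC$ is the cone of $\varphi$. By (Q3) and Theorem 4.1, $H_{g,d}(L\otimes_AC)=0$ for $4d<3g$. Applying Theorem 4.1 to $C\otimes\mathbb Q$ gives rational vanishing for $5d<4g$. Since $L\otimes_AC$ is the cone of $L\otimes_A\tilde\varphi$, its long exact sequence gives the stated ranges. ∎

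## 6. A $p$-adic section, and Theorems C and D

Fix a prime $p$, and call a space *acyclic* if it has the $\mathbb F_p$-homology of a point. We use the following standard consequence of the Serre spectral sequence.

$(*)$ An $\mathbb F_p$-homology isomorphism to a simply connected space has acyclic homotopy fibre.

**Lemma 6.1.** There is a map $T\to BO(n)^\delta$ such that the composite $T\to BO(n)$ has acyclic homotopy fibre.

*Proof.* Apply (Q6) to $H=SO(n)$. The morphism sets of $\mathcal O$ are discrete. We may therefore forget topologies and obtain a map of $\mathcal O$-diagrams
$$(H/P)^\delta/\!\!/H^\delta\to(H/P)/\!\!/H.$$
On each object it is equivalent to $BP^\delta\to BP$. By (Q7) and (Q6),
$$\big(\operatorname{hocolim}_{\mathcal O}(H/P)^\delta\big)/\!\!/H^\delta\to BH$$
is an $\mathbb F_p$-homology isomorphism.

The inner homotopy colimit is the nerve of the category of pairs $(H/P,x)$ with $x\in H/P$. Sending a pair to the stabilizer of $x$ is an $H$-equivariant functor to the discrete poset $\mathcal P$ of $p$-stubborn subgroups of $H$. This functor is an equivalence of categories. So $|\mathcal P|/\!\!/H^\delta\to BH$ is an $\mathbb F_p$-homology isomorphism, and its homotopy fibre is acyclic by $(*)$.

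The whole group $O(n)$ acts on $\mathcal P$ by conjugation. Put $T=|\mathcal P|/\!\!/O(n)^\delta$. The pullback of $T\to BO(n)$ to the double cover $BH$ is the map just considered, so it has the same homotopy fibre. ∎

**Proposition 6.2.** For $n\ge1$ there is an $(n+1)$-connected $GL_n$-space $\hat X$ with a fixed point, and an equivariant map $X_n\to\hat X$, such that
$$F_{X_n}(W)\to F_{\hat X}(W)$$
is an $\mathbb F_p$-homology isomorphism for every compact $n$-manifold $W$.

*Proof.* Taking germs at the origin gives a map $BO(n)^\delta\to B\Gamma_n$ over $BGL_n\simeq BO(n)$. So Lemma 6.1 gives a map $T\to B\Gamma_n$ over $BGL_n$.

Apply fibrewise $\mathbb F_p$-completion over $BGL_n$ [BK, I.8], and pull back the universal principal bundle. We obtain equivariant maps
$$X_n\to X'\leftarrow E'.$$
The first is the $\mathbb F_p$-completion of $X_n$. The space $E'$ is the completion of an acyclic space, so it is weakly contractible.

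Let $\hat X$ be the unreduced mapping cone of $E'\to X'$. It is weakly equivalent to $X'$, and its cone point is fixed. Since $X_n$ is $(n+1)$-connected, so is $\hat X$, and $X_n\to\hat X$ is an $\mathbb F_p$-homology isomorphism [BK, I.6, VI.5].

The homotopy fibre $Z$ of $X_n\to\hat X$ is $n$-connected, and it is acyclic by $(*)$. For $1\le k\le n$ the space $\Omega^{k-1}Z$ is simply connected. Applying $(*)$ inductively to $*\to\Omega^{k-1}Z$ shows that $\Omega^kZ$ is acyclic for $0\le k\le n$.

Each homotopy fibre of $F_{X_n}(W)\to F_{\hat X}(W)$ is a space of sections, relative to $\partial W$, of a fibration over $W$ with fibre $Z$. Build $W$ from $\partial W$ with finitely many cells of dimensions $k\le n$. This section space is then the top of a finite tower of fibrations over a point, with fibres equivalent to the spaces $\Omega^kZ$. Hence it is acyclic, which proves the proposition. ∎

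**Proof of Theorem D.** We may assume $n=\dim W\ge1$. Consider the factorization
$$B\mathrm{Diff}_\partial(W)^\delta\to\mathcal M_{\hat X}(W)\to B\mathrm{Diff}_\partial(W).$$
By (Q5) and Proposition 6.2, the first map is an $\mathbb F_p$-homology isomorphism on homotopy fibres over $B\mathrm{Diff}_\partial(W)$.

The fixed point of $\hat X$ defines a structure on $W$ that is invariant under all diffeomorphisms. As noted in §2, we may use its restriction as the boundary condition. So the second map has a section. Both properties persist after pulling back to the covering space $BD$.

By the Serre spectral sequence over $BD$, the first map is an isomorphism on homology and cohomology with coefficients in any local system of finite abelian $p$-groups. The section then gives the splittings in (1) for such systems. Decomposing into primary parts proves (1).

By passage to the colimit, $\iota_*$ is onto with coefficients in $\mathbb Q/\mathbb Z$. Every integral torsion class is the Bockstein of a class with these coefficients, so it lies in the image of $\iota_*$. By (1), an integral class in the kernel of $\iota^*$ vanishes modulo every positive integer. It is thus divisible by every positive integer, and so is zero if the group is finitely generated. This proves (2).

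By Thom's theorem, unoriented bordism satisfies $\mathfrak N_*(B)\cong H_*(B;\mathbb F_2)\otimes\mathfrak N_*$, naturally in $B$. So (1) implies that $\mathfrak N_*(B\mathrm{Diff}(W)^\delta)\to\mathfrak N_*(B\mathrm{Diff}(W))$ is onto. This is (3). ∎

**Proof of Theorem C.** Carry out §4 with $X=\hat X$ for $n=2$, taking $x_0$ to be the fixed point. Put $L_p=L\otimes\mathbb F_p$ and $I_p=I\otimes^{\mathbb L}\mathbb F_p$. By (Q5) and Proposition 6.2,
$$H_{g,d}(L_p)=H_d(G_g;\mathbb F_p),$$
compatibly with stabilization and with the projection to $\mathrm{Mod}_g$.

The constant structures $x_0\in F(g)$ are $D_g$-invariant and closed under concatenation. They define a section $\mathcal R\to\mathcal M$ of topological monoids. Thus $L$ is a right $R$-module, and the composite $R\to A\to L\to R$ is the identity. This gives $L_p\simeq R_p\oplus I_p$.

Let $Q$ be a left $R_p$-module with $H_{g,d}(Q)=0$ for $d<\mu g+c$, where $\mu\le1$. The module $N=A\otimes_RQ$ satisfies $R\otimes_AN\simeq Q$ and $I\otimes_AN\simeq I_p\otimes_{R_p}Q$. Theorem 4.1 gives
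$$H_{g,d}(I_p\otimes_{R_p}Q)=0\quad\text{for } d<\mu g+c+2.\tag{6.1}$$
Taking $Q=\mathbb F_p$, $\mu=1$ and $c=0$ proves the first assertion.

Now take the modules $Q_i$ of (Q4), and set
$$L_p/(\alpha_1,\dots,\alpha_i)=L_p\otimes_{R_p}Q_i\simeq Q_i\oplus(I_p\otimes_{R_p}Q_i).$$
This is the cone of $L_p\otimes\alpha_i$. For $i=r$, it has the asserted vanishing line by (6.1).

Finally, $Q_{i-1}$ is a compact module and $\alpha_i$ is not nilpotent, so the mapping telescope of $\alpha_i$ is nonzero. It is a summand of the telescope of $L_p\otimes\alpha_i$. Hence $L_p\otimes\alpha_i$ is not nilpotent. ∎
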